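# Polynomial-time computation of hyperbolic structures on cusped fibered 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute in polynomial time the complete hyperbolic structure on the mapping torus of a pseudo-Anosov map of a punctured surface. The input is the monodromy and a number $d$ of digits. The output is the solution of Thurston's gluing equations that gives the complete structure, together with the volume, to $d$ digits. The running time is polynomial jointly in the length of the monodromy, the Euler characteristic of the fiber, and $d$.

## 1. Introduction

Two consecutive problems in Thurston's 1982 survey [Th1] ask for algorithms. Problem 20 asks for the canonical form of a surface diffeomorphism. Problem 21 reads:

> *Develop a computer program to calculate hyperbolic structures on 3-manifolds.*

The two are linked by his theorem that the mapping torus of a pseudo-Anosov map is hyperbolic [Th3]. For Problem 20 there are now efficient algorithms. In particular, Margalit, Strenner, Taylor and Yurttaş [MSTY] compute the stretch factor and foliations of a pseudo-Anosov map in quadratic time. For Problem 21 there are programs that are fast in practice but may fail, and algorithms that always succeed but have no polynomial bound. We solve Problem 21 in polynomial time for cusped manifolds given as surface bundles.

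Let $S=S_{g,p}$ with $p\ge1$, and put $\chi=2g-2+p>0$. We present a mapping class $f$ by a sequence of flips $T_0\to\dots\to T_n$ of ideal triangulations, together with the orientation-preserving simplicial isomorphism $f\colon T_0\to T_n$. Each flip spans an ideal tetrahedron, and these form the layered triangulation of the mapping torus $M_f$.

Let $\rho\colon\pi_1S\to \mathrm{PSL}_2\mathbb C$ be discrete, faithful, and parabolic on peripheral elements. It places the ideal vertices of the universal cover at distinct points of $\widehat{\mathbb C}$. Lift an edge $e$ to the diagonal $v_1v_3$ of a positively labelled quadrilateral $v_1v_2v_3v_4$, and move $v_1,v_2,v_3$ to $\infty,1,0$. If $v_4$ moves to $-z_e$, then $z_e$ is the *shear* of $e$. We write $\zeta_e=\log z_e\in\mathbb C/2\pi i\mathbb Z$. The shears of a triangulation determine $\rho$ up to conjugacy, and the tetrahedron of the flip of $e$ has shape $-z_e$.

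For pseudo-Anosov $f$, the *fiber group* is the restriction to $\pi_1S$ of the holonomy of the complete hyperbolic structure on $M_f$, suitably oriented. Its shears determine that holonomy, and its shapes are the solution of the gluing equations belonging to the complete structure.

**Main Theorem.** *There is a deterministic algorithm that takes a presentation of a pseudo-Anosov map $f$ by $n$ flips and an integer $d$, and returns, with error at most $2^{-d}$,*

1. *the logarithms of the shears of the fiber group on $T_0,\dots,T_n$, and*
2. *the hyperbolic volume of $M_f$.*

*Its running time is polynomial in $\chi$, $n$ and $d$.*

Two triangulations that cross $N$ times are joined by at most $N$ flips [Mo]. So the input may also be a word in the standard Dehn twists and half-twists or, for fixed $S$, in any finite generating set. The hypothesis that $f$ is pseudo-Anosov can itself be checked in polynomial time [Ba1]. The theorem covers, for example, fibered link complements given by their monodromy, and the complement of a closed pseudo-Anosov braid together with its axis.

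We do not treat closed fibers. We also do not produce a geometric triangulation: some tetrahedra may be flat or negatively oriented.

*Computing model and running time.* We count bit operations. We output logarithms because our bound on $\log|z_e|$ is exponential in $n$. The polynomial in the theorem is large, and we do not estimate its degree.

*The idea of the algorithm.* We approximate the fiber group by a quasi-Fuchsian group whose ends differ by a power of $f$, and show that a polynomial power suffices. To compute this group we start from a Fuchsian group and move one end. Newton's method is only known to work within an exponentially small distance of the solution. However, the solution depends holomorphically on the moving end, so very accurate values at exponentially close parameters predict its value a definite distance away.

*Prior work.* Weeks's SnapPea [We] applies Newton's method to the gluing equations, with no guarantee of success. The algorithms of Manning [Ma] and Kuperberg [Ku] always terminate but have no polynomial bound. For once-punctured torus bundles and four-punctured sphere bundles, Guéritaud and Futer [Gu] find the structure by maximizing a concave volume function. This needs a geometric triangulation, and for other fibers even the veering triangulation is typically not geometric [FTW]. Hyperbolicity of $M_f$ can be decided [BW, Ba1] and certified [Ba2] efficiently, but those methods are topological and do not yield the metric. We know of no earlier polynomial-time algorithm for the volume that covers all monodromies on even one fiber with $3g-3+p\ge2$.

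Convergence of the quasi-Fuchsian approximation goes back to Thurston [Th3]. McMullen [Mc] and Brock–Bromberg [BB] established exponential convergence for closed surfaces, with constants obtained by compactness. Our convergence proof follows their plan, but it must allow cusps and keep every constant polynomial.

### 1.1. The main technical results

Flipping $e$ replaces $z_e$ by $1/z_e$. It multiplies the shears of $v_1v_2$ and $v_3v_4$ by $1+z_e$, and those of the other two sides by $(1+1/z_e)^{-1}$. The product of the shears around each puncture is $1$; we call these equations the *cusp conditions*.

Given a flip sequence, let $X_j$ be the Riemann surface built from unit equilateral triangles according to $T_j$. For $j\le t\le j+1$, obtain $X_t$ by replacing the two triangles at the flipped edge by a unit rhombus, whose angle at the ends of that edge decreases linearly from $2\pi/3$ to $\pi/3$. The *faces* of $X_t$ are the rhombus and the remaining triangles. We mark these surfaces by maps that are affine on faces, so the path $X_t$ has uniformly bounded Teichmüller speed.

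Let $Q(s,t)$ be the quasi-Fuchsian group with bottom end $X_s$ and top end $X_t$, and let $\zeta^j(s,t)$ be its vector of logarithmic shears on $T_j$. Given $f$, we extend its flip sequence by $T_{j+n}=f(T_j)$.

Throughout, $C$ is a positive absolute constant, $\mathrm{poly}(\chi)$ is a polynomial in $\chi$, and $P$ is a polynomial in $\chi+n$. These may grow from line to line.

**Theorem 1.1.** *Suppose that $3g-3+p\ge2$ and $f$ is pseudo-Anosov. For $k\ge P$ and $0\le j\le n$, the vector $\zeta^j(-k,k)$ is within $e^{-k/P}$ of the logarithmic shears of the fiber group on $T_j$.*

**Theorem 1.2.** *Given any flip sequence $T_0\to\dots\to T_m$, the vectors $\zeta^j(0,m)$ for $0\le j\le m$ can be computed to $d$ bits in time polynomial in $\chi$, $m$ and $d$.*

### 1.2. The algorithm

*Input.* A presentation of $f$ and a precision $d$.

*Step 1.* If $3g-3+p=1$, lift the flip sequence to the cover given by $\pi_1S\to H_1(S;\mathbb Z/2)$.

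*Step 2.* Take $k=P\cdot(d+P)$. Apply Theorem 1.2 to $T_{-k}\to\dots\to T_k$, with precision $d+P$.

*Step 3.* Compute $\bigl|\sum_{j=0}^{n-1}D(-z_{e_j})\bigr|$, where $e_j$ is the flipped edge of $T_j$ and $D$ is the Bloch–Wigner dilogarithm.

*Output.* The vectors $\zeta^0,\dots,\zeta^n$ and the number from Step 3. If Step 1 was used, we read the shears off lifted edges and divide the volume by the degree.

### 1.3. New tools and an outline of the proof

After an example, Section 3 proves the *folding lemma*: a flip never involves serious cancellation. This makes flips numerically stable. It also shows that $\operatorname{Re}\zeta$ follows, up to bounded error, the piecewise-linear action on measured laminations studied in [MSTY]. Section 4 gives estimates at the two ends.

Section 5 proves the *bounded shear lemma*, an effective double limit theorem for iteration of $f$. The *depth lemma* of Section 6 puts the middle triangulations deep in the convex core. The *inflexibility lemma* of Section 7 shows that deep shears hardly move. These three give Theorem 1.1.

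The *refinement lemma* of Section 8 is the Newton step for Theorem 1.2. Section 9 assembles the proofs.

We use the following known facts. Curves are essential, simple and nonperipheral, and $d_{\mathcal C}$ is distance in the curve graph. Facts (F1)–(F3) assume $3g-3+p\ge2$. A point is *$\delta$-thin* if it lies on a homotopically nontrivial loop shorter than $\delta$, and *$\delta$-thick* otherwise.

- **(F1)** If $i(a,b)>0$, then $d_{\mathcal C}(a,b)\le2\log_2 i(a,b)+2$ [He].
- **(F2)** A pseudo-Anosov $f$ satisfies $d_{\mathcal C}(c,f^kc)\ge k/(C\chi^2)$ for every curve $c$ [GT]. Its stretch factor satisfies $\log\lambda\ge1/(C\chi)$ [Pe].
- **(F3)** On a finite-area hyperbolic surface, every point outside cusp neighborhoods of a fixed size lies on a curve of length at most $L=C\log(\chi+2)$ [APT, Lemma 3.1].
- **(F4)** Fix $\epsilon$ below the Margulis constant. In a hyperbolic 3-manifold, the distance from a $\delta$-thin point to the $\epsilon$-thick part is at least $\frac12\log(1/\delta)-C_\epsilon$ [BM].

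## 2. An example

Let $S$ be the once-punctured torus, with edges $a,b,c$. Flip $c$ and then $a$, and let $f$ send $(a,b,c)$ to $(c',a',b)$, where primes denote the new edges. Put $\omega=e^{2\pi i/3}$. Since $(1+\omega)^2=(1+1/\omega)^{-2}=\omega$, the two flips act on shears by
$$(1,\omega^2,\omega)\mapsto(\omega,1,\omega^2)\mapsto(\omega^2,\omega,1).$$
This is a fixed point of $f$. Both tetrahedra are regular, and Step 3 gives $2D(e^{i\pi/3})=2.0298\ldots$, the volume of the figure-eight knot complement.

In general the degree of the fixed point equations can be exponential in $n$. The task is to find the one solution, up to complex conjugation, that is discrete and faithful.

## 3. The folding lemma

The main result of this section is a quantitative case of Thurston's uniform injectivity theorem [Th2]. Viaggi [Vi] has given other effective estimates for pleated surfaces.

**Proposition 3.1.** *For every quasi-Fuchsian group, ideal triangulation and edge $e$, we have $|1+z_e|\ge e^{-\mathrm{poly}(\chi)}$.*

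### 3.1. Preliminaries

Let $N$ be the quasi-Fuchsian manifold. Gluing ideal triangles with the real shears $\log|z_e|$ gives a complete hyperbolic surface $\Sigma$ of area $2\pi\chi$. It has a 1-Lipschitz pleated map into the convex core of $N$, and we also write $\Sigma$ for the image. The *center* of a triangle is the center of its inscribed disk. This disk is embedded in $\Sigma$ and has radius greater than $1/2$.

Fix $\epsilon_0<1/4$ with $2\epsilon_0$ below the Margulis constant. By (F4) we may assume that distinct components of the $\epsilon_0$-thin part, lifted to $\mathbb H^3$, are at least 20 apart.

**Lemma 3.2.** *There is $\epsilon_1\ge1/\mathrm{poly}(\chi)$, with $\epsilon_1<\epsilon_0$, such that $\epsilon_0$-thick points of $\Sigma$ map to $\epsilon_1$-thick points of $N$.*

*Proof.* Let $x$ be $\epsilon_0$-thick, and let $G$ be generated by the loops at $x$ of length at most $2R$. The $R$-ball about $x$ in $\mathbb H^2/G$ embeds in $\Sigma$. Suppose $G$ is trivial or cyclic. Moving a distance $R/2$ from $x$, away from the axis or cusp, we find an embedded disk of radius $R/2-C$ in this ball. Comparing areas gives $R\le2\log\chi+C$. So there are two noncommuting loops at $x$ of length $O(\log(\chi+2))$. Their images cannot both lie in one component of the thin part of $N$. Now apply (F4). ∎

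### 3.2. Proof of the folding lemma

Put $z=z_e$ and $\delta=|1+z|$, and suppose $\sqrt\delta<\epsilon_1/10$. Normalize the vertices to $\infty,1,0,-z$. For $3\le t\le\frac12\log(1/\delta)$, consider the points
$$r_1(t)=(1,e^{-t}),\qquad r_2(t)=(-z,e^{-t})$$
on two sides of the pleated quadrilateral. They are within $\sqrt\delta$ of each other in $\mathbb H^3$. In $\widetilde\Sigma=\mathbb H^2$ they are $1+ie^{-t}$ and $-|z|+ie^{-t}$, so their intrinsic distance $\Delta(t)$ satisfies $\sinh(\Delta/2)=(1+|z|)e^t/2$.

We claim that both points are $\epsilon_1/2$-thick in $N$. Otherwise both are $\epsilon_1$-thin in $N$, and hence $\epsilon_0$-thin in $\Sigma$. The two short loops commute by the Margulis lemma. So one nontrivial element moves both points of $\mathbb H^2$, and by convexity the segment between them, by less than $\epsilon_0$. But that segment passes within $0.1$ of the center of the triangle $\infty,1,0$, a contradiction.

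The $\epsilon_1/2$-thick part of $\Sigma$ is covered by $\mathrm{poly}(\chi)$ disks of radius $\epsilon_1/20$. If $\log(1/\delta)$ exceeds a suitable polynomial, the pigeonhole principle gives integers $t\ne t'$ and elements $g_1,g_2$ such that $g_ir_i(t')$ is within $\epsilon_1/10$ of $r_i(t)$ in $\mathbb H^2$, for $i=1,2$. In $\mathbb H^3$, the points $g_1r_1(t')$ and $g_2r_1(t')$ are then within $\epsilon_1/5+2\sqrt\delta<\epsilon_1/2$. So $g_1=g_2$, and $|\Delta(t)-\Delta(t')|\le\epsilon_1/5$. This contradicts the formula for $\Delta$. ∎

The *tropical flip* is the flip rule in logarithmic form, with $\log(1+e^x)$ replaced by $\max(0,x)$. It is 3-Lipschitz in the sup norm.

**Corollary 3.3.** *Let $\zeta$ be the logarithmic shears of a quasi-Fuchsian group.*

1. *A flip changes $\operatorname{Re}\zeta$ by the tropical flip, up to an error of $\mathrm{poly}(\chi)$.*
2. *A composition of $m$ flips is holomorphic and $e^{m\,\mathrm{poly}(\chi)}$-Lipschitz on the ball of radius $e^{-m\,\mathrm{poly}(\chi)}$ about $\zeta$. It and its derivative can be evaluated there in time polynomial in $\chi$, $m$, the precision, and the length of the argument.*

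*Proof.* The proposition gives $|1+z|\ge e^{-\mathrm{poly}(\chi)}\max(1,|z|)$ at every flip. This proves (1), and it bounds the derivative of $\log(1+e^\zeta)$. Real parts gain $O(1)$ bits per flip. We evaluate $\log(1+e^\zeta)$ directly when $\operatorname{Re}\zeta\le0$, and as $\zeta+\log(1+e^{-\zeta})$ otherwise. ∎

## 4. The ends

Fix an end of $Q(s,t)$ with flat surface $X$, and let $H$ be the conformal map from $\widetilde X$ to its component of the domain of discontinuity $\Omega$. At the bottom end we reverse the orientation of $S$.

In any face, each vertex is at distance at least $\sqrt3/2$ from the sides not containing it, and every point is within $0.72$ of a vertex. In particular no saddle connection is shorter than 1. So the unit ball about a vertex $v$ of the completed universal cover, with $v$ removed, is the universal cover of a punctured cone. Its angle $\Theta$ lies in $[\pi/3,C\chi]$.

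Choose a base side at each puncture. Let $vv_0$ be a lift of it, and let $\gamma$ be the counterclockwise generator of the stabilizer of $v$. Let $A_v$ be the Möbius map sending $v,v_0,\gamma v_0$ to $\infty,0,1$. With polar coordinates $(\varrho,\varphi)$ measured from $vv_0$, set $q=(\varrho e^{i\varphi})^{2\pi/\Theta}$ and write
$$h_v=A_v\circ H=\frac1{2\pi i}\log q+g_v(q).$$
The function $g_v$ depends only on the puncture. When working in a face at $v$, we choose $v_0$ within one turn of that face. Call a number *moderate* if it and its inverse are bounded by $\mathrm{poly}(\chi)$.

**Proposition 4.1.** *The following hold.*

1. *Each $g_v$ is holomorphic on the unit disk, and $|g_v|\le\mathrm{poly}(\chi)$ for $\varrho\le0.9$. The flat derivative $h_v'$ is moderate for $0.1\le\varrho\le0.9$.*
2. *For vertices $v,v'$ of a face, $A_vA_{v'}^{-1}(w)=c-\kappa/(w-c')$, with $\kappa$ moderate and $|c|,|c'|\le\mathrm{poly}(\chi)$. The value $h_{v'}-c'$ is moderate at points of the face within $0.9$ of $v'$ and at least $0.1$ from every vertex.*
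3. *The shears of $T_{\lfloor s\rfloor}$ and $T_{\lfloor t\rfloor}$ are moderate.*

*Proof.* The map $h_v$ is injective and $h_v\circ\gamma=h_v+1$. So $e^{2\pi ih_v}$ is a univalent function of $q$ on the punctured disk, with winding number one, and it extends with a simple zero. Koebe's distortion theorem bounds $g_v-g_v(0)$ and $h_v'$ as claimed, since $1-|q|\ge1/(C\chi)$ for $\varrho\le0.9$.

The transition has the stated form, with $c=A_v(v')$ and $c'=A_{v'}(v)$. Shimizu's lemma, applied to the parabolics fixing $v$ and $v'$, gives $|\kappa|\le1$. Since $h_{v'}$ omits $c'$, Koebe's quarter theorem gives $|h_{v'}-c'|\ge1/\mathrm{poly}(\chi)$ at the stated points. At the midpoint of $vv'$ we have
$$|h_v'|\,|h_{v'}-c'|^2=|\kappa|\,|h_{v'}'|.$$
Hence $\kappa$ and $h_{v'}-c'$ are moderate there. Taking $vv'$ to be a base side, this also bounds the constants $g_v(0)$, and then $c$ and $c'$. This proves (1) and (2).

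For three vertices of a face, $|A_v(v')-A_v(v'')|^2=|\kappa_{vv'}\kappa_{vv''}/\kappa_{v'v''}|$. Each shear is a ratio of two such differences, which proves (3). ∎

## 5. The bounded shear lemma

In this section and the next, $3g-3+p\ge2$ and $f$ is pseudo-Anosov. A *level* of $Q(s,t)$ is an integer $j\in[s,t]$.

**Proposition 5.1.** *For every level $j$ we have $\|\operatorname{Re}\zeta^j(s,t)\|_\infty\le e^P$.*

The proof rests on the familiar flaring property of pseudo-Anosov maps, for which we need polynomial constants.

### 5.1. The flat structure

Let $Y$ be a unit-area singular Euclidean structure on which $f$ acts affinely, stretching horizontally by $\lambda$. A flip at most triples intersection numbers with a triangulation, so $\lambda\le3^n$. Let $S^\circ$ be $S$ with the singular points removed. Then $|\chi(S^\circ)|\le C\chi$.

**Lemma 5.2.** *Every saddle connection of $Y$ has length at least $\ell_0=e^{-P}$.*

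*Proof.* Let $\sigma$ be a saddle connection of length $\ell$, and let $c$ be a curve of $S^\circ$ in the boundary of its regular neighborhood. A curve missing $\sigma\cup f^r\sigma$ would be within distance 1 of both $c$ and $f^rc$. By (F2) there is no such curve for $r=\lceil C\chi^2\rceil$. So each complementary region is a disk with at most one cone point, of angle at least $\pi$. Its area is at most the square of its perimeter. Thus $1\le(2(1+\lambda^r)\ell)^2$. ∎

Let $\widehat Y$ be a component of the double cover on which the foliations are orientable. It is nonpositively curved and has no closed geodesic shorter than $\ell_0$. So two segments in it that are shorter than $\ell_0/2$ cross at most once. Consequently:

$$\text{segments of lengths at most }\ell,\ell'\ge\ell_0\text{ cross at most }C\ell\ell'/\ell_0^2\text{ times.}\tag{5.1}$$

**Lemma 5.3.** *There is $k_0\le P$ with the following property. Let $s_1,s_2$ be subsegments of saddle connections, where $s_1$ has width 3 and absolute slope less than 1, and $s_2$ has height 3 and absolute slope greater than 1. Then $f^{k_0}s_1$ crosses $f^{-k_0}s_2$.*

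*Proof.* Lift to $\widehat Y$, which has area at most 2, and remove the singular points. Flow $s_1$ upward for unit time. Some trajectory returns to $s_1$, since otherwise we sweep out area 3. A first return $u_1$, together with part of $s_1$, forms a simple loop $a_1$. It has nonzero horizontal period, so it is essential and nonperipheral. Construct $a_2$ from $s_2$ in the same way, with a horizontal segment $u_2$.

By (5.1) and (F1), $d_{\mathcal C}(a_1,a_2)\le P$. So (F2) gives
$$d_{\mathcal C}(f^ka_1,f^{-k}a_2)\ge2k/(C\chi^2)-P.$$
Suppose $f^ks_1$ misses $f^{-k}s_2$. The remaining crossings correspond to those of the pairs $(f^{2k}u_1,s_2)$, $(s_1,f^{-2k}u_2)$ and $(f^ku_1,f^{-k}u_2)$. All these segments have bounded length. By (5.1) and (F1) the left side above is at most $P$, so $k\le P$. ∎

### 5.2. Measured laminations

Real shear coordinates on $T_j$ identify the compactly supported measured laminations with the real vectors whose sum around each puncture is zero. Changes of coordinates are tropical flips [FG]. Let $|\nu|_j$ be the sup norm of the coordinates of $\nu$. It is comparable to $i(\nu,T_j)$ within a factor $\mathrm{poly}(\chi)$. Indeed, shears are the differences of consecutive corner weights, and some corner at each puncture has weight zero.

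**Lemma 5.4.** *There is $l\le P$ such that $\max(|\nu|_{j-l},|\nu|_{j+l})\ge2|\nu|_j$ for all $\nu$ and $j$.*

*Proof.* Permuting the presentation cyclically, we may take $j=0$. Let $\mathsf w$ and $\mathsf h$ denote the total width and height of flat geodesic representatives, taken in the completed universal cover. These equal the intersection numbers with the two foliations. Rescale $Y$ diagonally so that $\mathsf w(T_0)=\mathsf h(T_0)=B$.

We first show $B\le e^P$. Count the saddle connections of $T_0$ with multiplicity. Those of absolute slope at most 2 have total width at least $B/2$, and each has width at least $\ell_0/3$. By (F2) there is $k_1\le P$ with $\lambda^{k_1}\ge9/\ell_0$. Then $f^{k_1}T_0$ contains at least $B/2$ nonoverlapping segments of the type $s_1$ in Lemma 5.3. Likewise $f^{-k_1}T_0$ contains at least $B/2$ of the type $s_2$. Transverse crossings of flat geodesics are essential. So for $k=k_0+k_1$,
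$$B^2/4\le i(f^kT_0,f^{-k}T_0)\le3^{2nk}\,\mathrm{poly}(\chi).$$

Next we show
$$e^{-P}|\nu|_0\le\mathsf w(\nu)+\mathsf h(\nu)\le e^P|\nu|_0.\tag{5.2}$$
By continuity it suffices to treat curves. In the completed surface, $\nu$ is homotopic to a path of at most $i(\nu,T_0)$ edges of $T_0$. This gives the upper bound.

For the lower bound, push the geodesic representatives of $\nu$ and $T_0$ slightly off the punctures. Since they are simple, each passage turns at most once around the puncture. Each pair of passages through a singular point then contributes $O(1)$ crossings. By Lemma 5.2 and (5.1), $i(\nu,T_0)\le e^PB(\mathsf w(\nu)+\mathsf h(\nu))$.

Finally, $\mathsf w(f^k\nu)+\mathsf h(f^{-k}\nu)=\lambda^k(\mathsf w(\nu)+\mathsf h(\nu))$. By (5.2) and (F2), the lemma holds with $l=kn$ for a polynomial $k$. ∎

*Proof of Proposition 5.1.* Choose $j$ between $\lfloor s\rfloor$ and $\lfloor t\rfloor$ maximizing $M=\|\operatorname{Re}\zeta^j\|_\infty$. Let $\nu$ have coordinates $\operatorname{Re}\zeta^j$ on $T_j$. By Corollary 3.3(1), for $|i-j|\le l$ the coordinates of $\nu$ on $T_i$ are within $e^P$ of $\operatorname{Re}\zeta^i$. If $j$ is within $l$ of an end, then $M\le e^P$ by Proposition 4.1(3). Otherwise Lemma 5.4 gives $2M\le M+e^P$. ∎

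## 6. The depth lemma

Hyperbolic distance is a poor measure of depth, because the cusps provide shortcuts. We therefore modify it.

Write each cusp of $N$ as $\{(x+iy,r):r\ge1/\epsilon_0\}$ modulo $x\mapsto x+1$. By (F4), choose $\epsilon\ge1/\mathrm{poly}(\chi)$, with $\epsilon\le\min(\epsilon_1,\epsilon_0/4)$, so that the $(L+5)$-neighborhood of each $\epsilon$-thin tube is $\epsilon_0$-thin. Define a pseudometric $d_*$ by using the length element $0$ in the $\epsilon$-thin tubes, $\epsilon_0|dy|$ in the cusps, and hyperbolic length elsewhere.

Let $K$ be the convex core, and let $\Sigma_j$ be the pleated surface of $T_j$.

**Proposition 6.1.** *For every level $j$ of $Q(s,t)$,*
$$d_*(\Sigma_j,\partial K)\ge\min(j-s,\,t-j)/P-P.$$

We first count short curves along the sweepout, in the manner of [FS] and [APT]. We then use a degree argument to show that the sweepout cannot double back.

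### 6.1. Counting levels

Choose curves $c_j$ crossing each edge of $T_j$ at most twice, with $c_{j+n}=f(c_j)$. By (F1) and (F2),
$$d_{\mathcal C}(c_i,c_j)\ge|i-j|/P-P.\tag{6.1}$$
By Proposition 5.1, $c_j$ has length at most $e^P$ on $\Sigma_j$. The collar lemma and (F1) then give:
$$\text{a curve of length at most }L\text{ on }\Sigma_j\text{ is within distance }P\text{ of }c_j.\tag{6.2}$$

The cusps of $\Sigma_j$ will mean those bounded by horocycles of length $\epsilon_0$. They map into the cusps of $N$, sending rays to vertical rays. Every other point of $\Sigma_j$ lies on a curve of length at most $L$, so it has depth at most $L$ in any cusp of $N$.

**Lemma 6.2.** *A $d_*$-ball of radius 2 meets $\Sigma_j$ for at most $P$ levels $j$. Each $\Sigma_j$ is covered by $\mathrm{poly}(\chi)$ $d_*$-balls of radius 1.*

*Proof.* For the first statement we find $\mathrm{poly}(\chi)$ curves such that every $\Sigma_j$ meeting the ball carries one of them with length at most $L$. This suffices by (6.1) and (6.2).

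If the ball meets an $\epsilon$-thin tube, it lies within distance 4 of the tube. The curve given by (F3) is then the core of the tube.

Otherwise there is an $\epsilon$-thick point $o$ such that each point of the ball is within distance $C$ of $o$, or lies vertically above such a point in a cusp. Sliding down a vertical ray of $\Sigma_j$ if necessary, we find a curve of length at most $L$ on $\Sigma_j$ passing within $L+C$ of $o$. The orbit of a lift of $o$ is $\epsilon$-separated. So only $\mathrm{poly}(\chi)$ elements move it by at most $3L+C$.

For the second statement, each $\epsilon$-thin collar of $\Sigma_j$ maps into one tube. Each point in a cusp of $\Sigma_j$ has $d_*$-distance zero from the boundary of that cusp. The rest of $\Sigma_j$ is $\epsilon$-thick and has area at most $2\pi\chi$, and on it $d_*$-length is at most $\mathrm{poly}(\chi)$ times intrinsic length. ∎

### 6.2. Ordering levels

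A path from the bottom end of $N$ to the top has algebraic intersection number one with each $\Sigma_j$. For disjoint such surfaces, write $\Sigma<\Sigma'$ if $\Sigma$ can be joined to the bottom avoiding $\Sigma'$, and $\Sigma'$ can be joined to the top avoiding $\Sigma$.

Exactly one of $\Sigma<\Sigma'$ and $\Sigma'<\Sigma$ holds. To see this, consider the first and last points where a path from bottom to top meets $\Sigma\cup\Sigma'$. They cannot lie on the same surface, since then some such path would avoid the other. For the same reason the two relations are exclusive.

**Lemma 6.3.** *Let $a,b,c$ be levels with $\Sigma_a<\Sigma_c<\Sigma_b$. Suppose $\Sigma_c$ has $d_*$-distance at least 1 from the other two surfaces. Then $c$ is within $P$ of the interval $I$ with endpoints $a,b$.*

*Proof.* The flip tetrahedra define a proper homotopy $F\colon S\times I\to N$ through the surfaces $\Sigma_l$, stationary off the flipped quadrilaterals. It has degree $\pm1$ over $\Sigma_c$.

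Let $\gamma$ be a curve of length at most $L$ on $\Sigma_c$ through a triangle center $o$. Approximate it, within $d_*$-distance $1/2$, by a generic loop $\gamma'$ made of $\mathrm{poly}(\chi)$ short geodesic segments. Then $F^{-1}(\gamma')$ is a closed 1-manifold. Some component $\delta$ maps to $\gamma'$ with nonzero degree, so $\delta$ is homotopic to a nonzero power of $\gamma$.

The levels met by $\delta$ form a nonempty interval $J\subset I$. Each of their surfaces meets $\gamma'$, so $|J|\le P$ by Lemma 6.2.

We claim that $\gamma'$ crosses each $\Sigma_l$ at most $e^P$ times. By Proposition 5.1, the part of a triangle farther than $e^P$ from its center is too deep in a cusp to meet $\gamma'$. The rest of a lifted triangle is covered by $e^P$ unit balls. Since $o$ is $\epsilon_1$-thick, each ball meets at most $\mathrm{poly}(\chi)$ lifts of the segments of $\gamma'$. Each lift crosses the triangle at most once. This proves the claim.

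Thus $\delta$ consists of at most $e^P$ arcs, each lying in one tetrahedron or over one triangle. Project $\delta$ to the dual graph of $T_l$ for some $l\in J$. Each flip multiplies lengths by at most $C$, so $i(\gamma,T_l)\le e^P$. By (F1), $d_{\mathcal C}(\gamma,c_l)\le P$. Now (6.1) and (6.2) give $|c-l|\le P$. ∎

*Proof of Proposition 6.1.* Put $R=d_*(\Sigma_j,\partial K)$. Take a path $\pi$ of $d_*$-length at most $R+1$ from $\Sigma_j$ to $\partial K$, say to the top component. By Lemma 6.2, at most $P(R+1)$ levels come within $d_*$-distance 1 of $\Sigma_j\cup\pi$. At most $P$ levels come within distance 1 of any one other surface.

Let $P_0$ be the bound in Lemma 6.3. Suppose $\min(j-s,t-j)$ exceeds a sufficiently large polynomial times $R+1$. Then we can choose levels $a<j-P_0$ and $b>j+P_0$ whose surfaces are at $d_*$-distance at least 1 from each other and from $\Sigma_j\cup\pi$.

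Extend $\pi$ to the top end outside $K$. This shows $\Sigma_a<\Sigma_j$ and $\Sigma_b<\Sigma_j$. So either $\Sigma_a<\Sigma_b<\Sigma_j$ or $\Sigma_b<\Sigma_a<\Sigma_j$. Both contradict Lemma 6.3. ∎

## 7. The inflexibility lemma

Let $N=\mathbb H^3/\Gamma$ be quasi-Fuchsian, let $\Sigma$ be the pleated surface of an ideal triangulation, and put $R=d_*(\Sigma,\partial K)$.

**Proposition 7.1.** *The derivative of $\zeta_e$ in the direction of an invariant Beltrami differential $\mu$ satisfies*
$$|\dot\zeta_e|\le\mathrm{poly}(\chi)\,(1+|\operatorname{Re}\zeta_e|)^2\,e^{-R/C}\,\|\mu\|_\infty.$$

As in [BB], the decay comes from a Bochner formula. We add a treatment of rank-one cusps, and an Agmon-type weighted estimate for the thin parts. Normalize $\|\mu\|_\infty=1$.

### 7.1. Representing the deformation

Let $E$ be the flat $\mathfrak{sl}_2\mathbb C$-bundle over $N$ with its canonical metric. For $E$-valued 1-forms with $\phi,d\phi,d^*\phi\in L^2$, we have
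$$\|\phi\|^2\le\|d\phi\|^2+\|d^*\phi\|^2.\tag{7.1}$$
This is the Weitzenböck formula of Matsushima and Murakami [MM]; see also [HK]. Its zeroth-order term acts on $T^*N\otimes E\cong\mathbb C^3\otimes\mathbb C^3$ with eigenvalues $1,3,4$ on the traceless symmetric, skew and scalar parts. Completeness of $N$ extends the inequality beyond compactly supported forms.

Let $W$ be a continuous vector field on $\widehat{\mathbb C}$ with $\bar\partial W=\mu$. The cocycle of the deformation is $c(\gamma)=W-\gamma_*W$. A *representative* is a closed, locally $L^2$ form on $N$ in the class of $c$.

Following Thurston's visual averaging (see [Mc]), let $\xi(x)$ be the $L^2$-projection of $W$ to $\mathfrak{sl}_2\mathbb C$ in the visual metric at $x$. Then $\xi(\gamma x)=\gamma_*\xi(x)+c(\gamma)$, so $d\xi$ is a representative. It is bounded by $C$. Indeed, it is unchanged by adding an element of $\mathfrak{sl}_2\mathbb C$ to $W$, and modulo these $W$ has sup norm at most $C$ in any visual metric.

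*Cutting off.* Let $\omega$ be a representative and $\psi$ a locally Lipschitz function, with $\psi\omega$ and $\alpha=d\psi\wedge\omega$ in $L^2$. Project $\psi\omega$ orthogonally to the closure of the differentials of compactly supported sections, and let $\beta$ be the remainder. Then $d^*\beta=0$ and $d\beta=\alpha$, so $\|\beta\|\le\|\alpha\|$ by (7.1). The form $\psi\omega-\beta$ is exact, being an $L^2$-limit of exact forms. Hence $(1-\psi)\omega+\beta$ is a representative that equals $\beta$ wherever $\psi=1$.

The unit neighborhood of $K$ has finite volume, and its part outside $K$ has volume at most $C\chi$ by the bound on bending in [Br]. Cutting off $d\xi$ across this shell gives a representative whose $L^2$-norm on $K$ is at most $C\sqrt\chi$.

### 7.2. Decay

Let $u=d_*(\Sigma,\cdot)$, and let $N'$ be $N$ with the regions $r>2/\epsilon_0$ of the cusps removed. The function $u$ is 2-Lipschitz on $N'$, is constant on each $\epsilon$-thin tube, and depends only on $y$ in each cusp. Also $\{u<R\}\subset K$.

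**Lemma 7.2.** *There is an absolute constant $C_1$ with the following property. Let $\omega$ be a representative and let $k<R$. Then there is a cutoff, with $\psi=1$ on $\{u\le k-C_1\}$, for which $\alpha$ is supported in the $\epsilon$-thick part of $N'$ and*
$$\|\alpha\|\le\tfrac12\|\omega\|_{L^2(N'\cap\{u\le k\})}.$$

*Proof.* We first change $\omega$ in the cusps by an exact form. The deformation preserves parabolics, so in each cusp $\omega=d\eta$ for a section $\eta$. Let $\tau$ be the parallel section given by translation.

The slices $\{y=\text{const},\ 1\le\epsilon_0r\le2\}$ are compact and isometric, together with their bundles. Their parallel sections are the multiples of $\tau$. Let $F(y)\tau$ be the orthogonal projection of $\eta$ on a slice. The Poincaré inequality gives $\|\eta-F\tau\|\le C\|\omega\|$ on each slice.

Let $\kappa(r)$ decrease from 1 to 0 across the slices. Replace $\omega$ in the cusp by
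$$\omega'=d\bigl(\kappa\eta+(1-\kappa)F\tau\bigr).$$
Above the slices this is $F'(y)\,dy\otimes\tau$, which is square integrable over bounded ranges of $y$.

Let $\psi$ be the function of $u$ that falls linearly from 1 at $k-C_1$ to 0 at $k$. Its support lies in $K$, so $\psi\omega'\in L^2$. In a cusp $d\psi$ is a multiple of $dy$, so
$$d\psi\wedge\omega'=d\psi\wedge\bigl(\kappa\,\omega+d\kappa\otimes(\eta-F\tau)\bigr).$$
This vanishes outside $N'$. Also $d\psi=0$ in the tubes. Therefore $\|\alpha\|\le(C/C_1)\|\omega\|_{L^2(N'\cap\{u\le k\})}$, and we take $C_1=2C$. ∎

**Lemma 7.3.** *Some representative is smooth near $\Sigma$ and satisfies there*
$$|\omega(x)|\le M\bigl(1+\operatorname{dist}(x,N_\epsilon)\bigr),\qquad M=\mathrm{poly}(\chi)\,e^{-R/C},$$
*where $N_\epsilon$ is the $\epsilon$-thick part.*

*Proof.* If $R$ is bounded, use $d\xi$. Otherwise apply Lemma 7.2 repeatedly, stopping while $\psi=1$ on $\{u\le6\}$. The final $\alpha$ has norm at most $C\sqrt\chi\,e^{-R/C}$. Its support lies in $N_\epsilon$ and is at distance more than 1 from $\Sigma$. Near $\Sigma$ the final representative equals $\beta$.

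Fix $x\in\Sigma$ and put $a=2+\operatorname{dist}(x,N_\epsilon)$. Consider the weight
$$w=(1-1/a)\min(\operatorname{dist}(\cdot,N_\epsilon),a),$$
which vanishes on the support of $\alpha$. For $\phi=e^w\beta$ we have $d\phi=\alpha+dw\wedge\phi$ and $d^*\phi=-\iota_{\nabla w}\phi$. So (7.1) gives $\|\phi\|\le\|\alpha\|+(1-1/a)\|\phi\|$, that is, $\|\phi\|\le a\|\alpha\|$. Since $w\ge a-4$ on $B(x,1)$,
$$\|\beta\|_{L^2(B(x,1))}\le Ca\,e^{-a}\|\alpha\|.$$

A unit ball in $\mathbb H^3$ covers $B(x,1)$ with multiplicity at most $C\epsilon^{-3}e^{2a}$. This follows by packing the orbit of the nearest thick point into a ball of radius $a$. The lift of $\beta$ is closed and coclosed on the unit ball. The interior elliptic estimate gives $|\beta(x)|\le C\epsilon^{-3/2}a\|\alpha\|$. ∎

### 7.3. Proof of the inflexibility lemma

Lift the representative of Lemma 7.3 and write it as $d\xi$, with $\xi(\gamma x)=\gamma_*\xi(x)+c(\gamma)$. Triangle centers are $\epsilon$-thick. So at distance $l$ from a center, $|d\xi|\le M(1+l)$ on $\widetilde\Sigma$.

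Let $v$ be a vertex of a lifted triangle with center $o$. We claim that the velocity of $v$ is the limit of the values $\xi(x)(v)$ as $x\to v$ along the ray from $o$. Put $v=\infty$ and let $\gamma$ generate its stabilizer. Write $c(\gamma)=\eta-\gamma_*\eta$ with $\eta\in\mathfrak{sl}_2\mathbb C$, so that the velocity is $\eta(v)$. Write $\xi-\eta=(a_0+a_1z+a_2z^2)\partial_z$. This section is $\gamma$-equivariant. Going once around the cusp at distance $l$ therefore changes $a_1$ by a fixed nonzero multiple of $a_2$. The path has length $O(e^{-l})$, so $a_2=O((1+l)e^{-l})$. This proves the claim.

An element of unit norm at distance $l$ along the ray has value at $v$ of size at most $Ce^{-l}$, in the visual metric at $o$. So the velocity of $v$ differs from $\xi(o)(v)$ by at most $CM$. Let $\xi_\Delta\in\mathfrak{sl}_2\mathbb C$ be the element matching the velocities of all three vertices of the triangle $\Delta$. Then $\xi_\Delta-\xi(o)$ has norm at most $CM$ at $o$.

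Let $\Delta,\Delta'$ be the triangles adjacent to $e$, and put the ends of $e$ at $0$ and $\infty$. Then $\xi_\Delta-\xi_{\Delta'}=\pm\dot\zeta_e\,z\partial_z$. The centers are joined in $\widetilde\Sigma$ by a path of length at most $|\operatorname{Re}\zeta_e|+2$ that stays within distance 1 of $e$. Along this path the coefficient of $z\partial_z$ is a uniformly bounded functional. Integrating $d\xi$ gives $|\dot\zeta_e|\le CM(1+|\operatorname{Re}\zeta_e|)^2$. ∎

## 8. The refinement lemma

Fix an arbitrary sequence of $m$ flips and a rational $t\in[0,m]$. In this section $P$ is a polynomial in $\chi+m$.

The *state* at $t$ consists of $\zeta^0(0,t)$ and the functions $g_v$ at both ends of $Q(0,t)$. A *trial state* is a tuple of the same kind, with $\zeta$ in the affine space defined by the cusp conditions and with arbitrary holomorphic $g_v$. We use the sup norm, measuring the $g_v$ on $\varrho\le0.8$. A *$b$-bit approximation* is a trial state within $2^{-b}$ of the state whose $g_v$ are polynomials of degree $O(\chi b)$.

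**Proposition 8.1.** *There is $b_0\le P$ such that a $b_0$-bit approximation can be improved to a $b$-bit approximation in time polynomial in $\chi$, $m$, $b$ and the length of $t$.*

The method matches power series on overlapping disks, as Hejhal's method does for modular forms (see [KMSV]). The point here is a uniform bound for the linearized equations.

### 8.1. The linearized equations

A trial state near the state determines the top shears by flips. It therefore determines a representation, the positions of all vertices, and the maps $A_v$ at both ends. For vertices $v,v'$ of a face, define the *residual*
$$h_v-A_vA_{v'}^{-1}\circ h_{v'}$$
on the *lens*, the part of the face within $0.8$ of both. Up to deck transformations there are $O(\chi)$ residuals, and they vanish at the state. By Corollary 3.3 and Proposition 4.1, they depend holomorphically on the trial state and are bounded by $e^P$ on a ball of radius $e^{-P}$.

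We use the infinitesimal form of Bers's theorem [Be]. Taking the class of the cocycle $W-\gamma_*W$ is an isomorphism from the tangent space of the product of the two Teichmüller spaces onto the classes in $H^1(\Gamma;\mathfrak{sl}_2\mathbb C)$ that vanish on peripheral subgroups.

**Lemma 8.2.** *Suppose a tangent vector at the state has linearized residuals bounded by $\eta$. Then it, and the induced variation of the top logarithmic shears, have norm at most $\mathrm{poly}(\chi)\,\eta$.*

*Proof.* Let $c$ be the cocycle of the variation. Differentiating the local maps $A_v^{-1}\circ h_v$ gives holomorphic vector fields $V_v$ on the images of the $0.8$-balls, with $V_{\gamma v}=\gamma_*V_v+c(\gamma)$. In the chart $A_v$, the difference $V_v-V_{v'}$ is the linearized residual. By Proposition 4.1 it has flat size at most $\mathrm{poly}(\chi)\eta$.

Take an invariant smooth partition of unity $\psi_v$ with bounded gradients, subordinate to the $0.76$-balls, and put $V=\sum\psi_vV_v$ on $\Omega$. Then $V-\gamma_*V=c(\gamma)$. The Beltrami differential $\mu=\bar\partial V$ is invariant, vanishes near the punctures, and satisfies $\|\mu\|_\infty\le\mathrm{poly}(\chi)\eta$. Extend it by zero and solve $\bar\partial W=\mu$ on $\widehat{\mathbb C}$.

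We claim that $V-W\in\mathfrak{sl}_2\mathbb C$. By Bers's theorem, the cocycle of $V-W$ is that of a field $W'$ on $\widehat{\mathbb C}$, where $\mu'=\bar\partial W'$ is smooth on $\Omega$, invariant, and zero near the punctures. The field $U=V-W-W'$ is invariant.

Near a puncture, in the chart $A_v$, the field $U$ is holomorphic, periodic, and of polynomial growth, and so it is bounded. Thus $U$ descends to a smooth field on the compactified ends that vanishes at the punctures. Hence $\mu'=-\bar\partial U$ is infinitesimally trivial, and we may choose $W'\in\mathfrak{sl}_2\mathbb C$. Now $U$ is holomorphic, so it is zero because $\chi>0$. This proves the claim, and we normalize $W=V$.

The velocities of the parabolic fixed points are determined by the cocycle, so they are the values of $W$. The shears, and the values $h_v(x)$, are cross-ratios. Under the quasiconformal deformation with coefficient $\tau\mu$, cross-ratios are holomorphic for $|\tau|<1/\|\mu\|_\infty$ and omit $0,1,\infty$. Schottky's theorem and Proposition 4.1 bound their derivatives by $\mathrm{poly}(\chi)\|\mu\|_\infty$. This bounds the variation of $\zeta$ at both ends.

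On the circle $\varrho=0.8$, the fields $V_v$ and $V$ differ by at most $\mathrm{poly}(\chi)\eta$. So the variation of $g_v$ is bounded there, and inside the circle by the maximum principle. ∎

### 8.2. Proof of the refinement lemma

It suffices to gain one bit. Let $y$ be a $b$-bit approximation with $b\ge b_0$. Restrict to trial states whose functions are polynomials of degree at most $k=C\chi b$. Let $y^*$ be the truncation of the state to this degree. By Proposition 4.1(1), its error on $\varrho\le0.85$ is at most $e^P4^{-b}$.

Take a grid of mesh $1/(k\,\mathrm{poly}(\chi))$ in each face. Let $\mathcal R$ be the vector of values of the residuals at grid points in, or adjacent to, the lenses. By Bernstein's inequality, polynomials of degree $k$ have derivative at most $Ck$ times their norm at these points.

For a fine enough mesh, Lemma 8.2 therefore gives $\|D\mathcal R(\delta)\|\ge\|\delta\|/\mathrm{poly}(\chi)$ at the state, for all variations $\delta$ of degree at most $k$. The same holds at $y$ if $b_0$ is a large enough polynomial.

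Let $y'$ minimize $\|\mathcal R(y)+D\mathcal R_y(y'-y)\|_2$. Comparing with the competitor $y^*$,
$$\|D\mathcal R_y(y'-y^*)\|_2\le2\|\mathcal R(y)+D\mathcal R_y(y^*-y)\|_2\le e^Pk^C4^{-b}.$$
So $y'$ is within $2^{-b-2}$ of the state, again for $b_0$ large enough.

This least squares problem has polynomial size. Scale the monomials to have norm one on $\varrho\le0.8$. Then its entries and the inverse of its least singular value are at most $e^Pk^C$. The entries can be computed to polynomially many bits by Corollary 3.3. So $y'$ can be found, within a further error of $2^{-b-2}$, in polynomial time. ∎

## 9. Proofs of the theorems

*Proof of Theorem 1.1.* Propositions 5.1, 6.1 and 7.1 show that for every level $j$,
$$\|\partial_s\zeta^j\|+\|\partial_t\zeta^j\|\le\exp\bigl(P-\min(j-s,t-j)/P\bigr).\tag{9.1}$$
Integrate along $(s,t)=(-k,k)$. For $0\le j\le n$, the vectors $\zeta^j(-k,k)$ converge at the claimed rate.

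Normalized by one triangle, the representations converge to some $\rho$. It is discrete and faithful by Chuckrow's theorem [Ch], it is parabolic on peripheral elements, and it has the limiting shears.

Under the identification $f\colon T_0\to T_n$ we have $\zeta^n(-k,k)=\zeta^0(-k-n,k-n)$. By (9.1), the latter has the same limit as $\zeta^0(-k,k)$. So $\rho\circ f_*$ is conjugate to $\rho$, and $\rho$ extends to $\pi_1M_f$.

The extension is discrete because it normalizes a nonelementary discrete group. It is faithful because no nonzero power of $f_*$ is inner. By Thurston's theorem [Th3] and Mostow–Prasad rigidity, it is the holonomy of the complete structure. ∎

*Proof of Theorem 1.2.* Here $P$ is a polynomial in $\chi+m$. We compute a $b_0$-bit approximation at $t=0,\frac1{200},\frac2{200},\dots,m$.

*Sampling.* To obtain such an approximation, it suffices to know $P$ bits of the bottom shears, and of each $h_v$ at $P$ equally spaced points of the circle $\varrho=0.8$. Indeed, by Proposition 4.1(1), interpolation at $k$ points recovers $g_v$ with error $\mathrm{poly}(\chi)e^{-k/(C\chi)}$ plus $k$ times the error in the data. We then project $\zeta$ to the cusp conditions.

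Conversely, an approximation evaluates $h_v$ at any point of a face at $v$ that is within $0.9$ of $v$ and at least $0.1$ from every vertex. We use a vertex $v'$ within $0.72$ of the point, and the transition $A_vA_{v'}^{-1}$. This also handles the change of faces and base sides at integer times.

*The start.* At $t=0$ the group is Fuchsian and all shears are 1. On each triangle, $H$ is the Riemann map onto an ideal triangle. This fixed function is an inverse Schwarz–Christoffel map followed by a ratio of elliptic integrals. It can be evaluated in polynomial time away from the vertices.

*A step.* Suppose we have an approximation at $t_0$, and put $t_1=t_0+\frac1{200}$. Choose the sample points for $t_1$, and transport them to other times by the affine markings. Let $G(t)$ be a bottom shear, or the value of some $h_v$ at one of these points.

For complex $t$ with $|t-t_0|<1/2$, the rhombus becomes a parallelogram, and the Beltrami coefficient of the affine map is holomorphic in $t$. By the Ahlfors–Bers theorem, the cross-ratio $G$ extends holomorphically to this disk and omits $0,1,\infty$. Schottky's theorem and Proposition 4.1 give $|G|\le\mathrm{poly}(\chi)$ for $|t-t_0|\le1/4$.

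Take $k\le P$ nodes $t_0+i\eta$, $0\le i<k$, where $\eta$ is a power of 2 with $\log(1/\eta)\le P$. The bound on $G$, which applies equally to the sample points for the nodes, makes these values $\mathrm{poly}(\chi)$-Lipschitz in $t$. So if $\eta$ is small enough, the refined approximation at $t_0$ yields a $b_0$-bit approximation at every node. By Proposition 8.1 we can then compute $G$ at the nodes with error at most $(\eta/2)^k$, which requires polynomially many bits.

Evaluate the Lagrange interpolant of these values at $t_1$. By Hermite's contour formula, the exact interpolant differs from $G(t_1)$ by at most $\mathrm{poly}(\chi)2^{-k}$. The Lagrange basis polynomials are at most $\eta^{-k}$ at $t_1$, so the errors at the nodes contribute at most $k2^{-k}$. For a suitable polynomial $k$, sampling now gives a $b_0$-bit approximation at $t_1$.

There are $200m$ steps, each of polynomial cost. At $t=m$ we refine to $d+P$ bits and apply the flips, using Corollary 3.3(2). ∎

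*Proof of the Main Theorem.* The cover in Step 1 is characteristic, has degree at most 8, and satisfies $3g-3+p\ge2$. The map $f$ lifts to a pseudo-Anosov map with at most $8n$ flips. Its fiber group is a subgroup of the original one and has the lifted shears. So we may assume $3g-3+p\ge2$.

By Theorem 1.1, the shears sought in Step 2 approximate those of the fiber group to $d+P$ bits. By Theorem 1.2 they are computed in polynomial time. This proves (1).

The layered tetrahedra form a relative fundamental cycle of $M_f$. So the sum of their signed volumes $D(-z_{e_j})$ is $\pm\operatorname{vol}(M_f)$; see [NY]. By Propositions 3.1 and 5.1, $D(-e^\zeta)$ is $e^P$-Lipschitz near the relevant arguments. It is computable in polynomial time, and it is negligible when $|\operatorname{Re}\zeta|$ is much larger than the precision. This proves (2). ∎
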